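\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\lint}{\llbracket}
\newcommand{\rint}{\rrbracket}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\gb}{\beta}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\gep}{\varepsilon}
\newcommand{\ldom}{\preccurlyeq}

\title[Wetting and layering for the Ising model]{Wetting and layering for the three dimensional Ising model beyond the perturbative regime}
\author{Claude}
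\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising model in the half-space $\bbZ^2\times\mathbb N$, with a boundary field $h$ which favors the plus phase and a bulk field $-\gl$ which favors the minus phase. It has long been predicted that, when interfaces are rigid, the plus film covering the wall grows through infinitely many first-order layering transitions. Rigorous results have so far required a very low temperature. We establish the prediction for every $\gb>\gb_*$, where
$$\gb_*<\tfrac12\log(1+\sqrt2),$$
that is, up to and beyond the critical temperature of the planar model. More precisely, when the wall is wet, every layer of large index $n$ switches discontinuously from plus to minus at a value $\gl_n>0$, and $\gl_n\to0$. At zero bulk field, in the same range of temperatures, we prove that the wetting point is either an accumulation point of layering transitions, or a first-order transition from which a prewetting line emanates. The proof uses no expansion.
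\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: the growth of a film on a wall}

Place the minus phase of the three dimensional Ising model in contact with a wall which attracts pluses. When the attraction exceeds a threshold $h_w(\gb)$, the wall is wet: a plus film of unbounded thickness separates it from the bulk. The thickness can be made finite in two ways, by weakening the attraction or by adding a small bulk field $-\gl$ in favor of the minus phase. A basic question is how the film diverges when the wet regime is approached along either of these paths.

\medskip

The answer is expected to depend on the rigidity of the interface which bounds the film. A rigid interface sits between two lattice layers and should move from one position to the next by a first-order transition. Below the roughening temperature, complete wetting should thus be preceded by an infinite sequence of \emph{layering transitions}. This scenario was put forward by de Oliveira and Griffiths \cite{dOG} and developed by Pandit, Schick and Wortis \cite{PSW}. We refer to \cite{IV} for a mathematical survey.

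\medskip

The wetting threshold of the Ising model was constructed at all temperatures by Fr\"ohlich and Pfister \cite{FP1,FP2}, who also proved that the first layering transition in the bulk field occurs at low temperature. An infinite sequence of such transitions was obtained by Basuev \cite{Ba} by contour methods, for $\gb$ sufficiently large. At zero bulk field, formal expansions of the first layering lines were computed in \cite{ADM1}.

\subsection{From the Solid-on-Solid model to the Ising model}

Much of the literature has turned to the Solid-on-Solid (SOS) approximation, in which the interface is the graph of a function. For SOS, layering in a bulk field was proved in \cite{DM,CM}. At zero bulk field, after the work \cite{ADM2}, Lacoin identified the wetting point and the critical behavior \cite{L1}, and then proved that infinitely many layering transitions accumulate at this point \cite{L2}. The motivation given in \cite{L1} for this study is the corresponding problem for the Ising model.

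\medskip

The rigorous layering results quoted above all require $\gb$ to be sufficiently large, because they evaluate the free energy of each possible height by a convergent expansion. The differences between these free energies vanish exponentially fast with the height, and there seems to be no way of computing them at a moderate temperature.

\medskip

In this paper we work with the Ising model itself and avoid this computation. Our results hold for all $\gb>\gb_*$, where $\gb_*$ is strictly smaller than the critical inverse temperature of the planar model.
\begin{itemize}
\item[(A)] For every wet wall, the film grows through infinitely many first-order transitions as $\gl\downarrow0$. Each high layer has its own transition point, and for a wall of frozen pluses these points are distinct.
\item[(B)] At $\gl=0$, either layering transitions accumulate at $h_w(\gb)$, or wetting is of first order and is the endpoint of a prewetting line. In both cases the wall free energy fails to be $C^1$ in every neighborhood of $h_w(\gb)$.
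\end{itemize}
The planar critical point is $\gb\approx0.441$, and simulations place the roughening point at $\gb\approx 0.408$ \cite{HP}. Our range therefore contains more than nine tenths of the interval of temperatures in which layering is expected.

\medskip

Two of our ingredients are classical. One is the folding argument by which van Beijeren \cite{vB} proved rigidity below the planar critical temperature (see also \cite{MM}). The other is the use of chessboard estimates \cite{FILS} to force a discontinuity, as in the work of Koteck\'y and Shlosman \cite{KS}. Folding requires an exact reflection symmetry, which the wall and the bulk field destroy. Our main observation, Lemma \ref{compare}, is that the thermodynamic identity which characterizes a wet wall restores this symmetry, up to an error which chessboard estimates can absorb.

\section{Model and results}

\subsection{The Ising model in a half-space}

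Let $\bbH:=\bbZ^2\times\{1,2,\dots\}$. We call $\bbZ^2\times\{z\}$ the \emph{layer} $z$, and write $\lint a,b\rint=[a,b]\cap\bbZ$. Given $\gb>0$ and a bounded sequence of fields $g=(g_z)_{z\ge1}$, we consider the Gibbs states on $\{-1,1\}^{\bbH}$ associated with the formal weight
\begin{equation}\label{weight}
\exp\Big(\gb\sum_{\{x,y\}\subset\bbH,\ x\sim y}\gs_x\gs_y+\sum_{x\in\bbH}g_{x_3}\gs_x\Big).
\end{equation}
We let $\mu^+_g$ and $\mu^-_g$ be the states obtained with plus and minus boundary conditions. They are invariant under horizontal translations, and $m^\pm_z(g)$ denotes the mean of a spin of the layer $z$. We are interested in the fields
\begin{equation}\label{fields}
g_z=h\ind_{\{z=1\}}+w_z-\gl,\qquad h\in[0,\gb],\quad \gl\ge0 .
\end{equation}
The value $h=\gb$ amounts to freezing a layer of pluses at height $0$. The sequence $w$ is fixed, non-negative, non-increasing and summable. It allows for a long range attraction, such as the van der Waals potential $w_z=az^{-3}$ of \cite{dOG}, and may be taken to be $0$. For the fields \eqref{fields} we write $\mu^\pm_{h,\gl}$ and $m^\pm_z(h,\gl)$. When $w\equiv0$ and $\gl=0$, we simply write $\mu^\pm_h$ and $m^\pm_z(h)$.

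\medskip

We let $\gb_c(d)$ denote the critical inverse temperature on $\bbZ^d$, so that $\gb_c(2)=\frac12\log(1+\sqrt2)$. The two pure phases on $\bbZ^3$ at zero field are denoted by $\mu^\pm$, and $m^*$ is the spontaneous magnetization.

\subsection{The wetting problem for the Ising model}

We say that the wall is \emph{wet} at $h$ if $\mu^-_h=\mu^+_h$.

\begin{theorema}[From \cite{FP1,FP2}]\label{FP}
For $\gb>\gb_c(3)$, there exists $h_w=h_w(\gb)\in(0,\gb]$ such that the wall is not wet for $h\in[0,h_w)$, and is wet for $h\in(h_w,\gb]$ and for $h=\gb$.
\end{theorema}

The wall free energy of the minus phase is, up to sign, a primitive of the non-decreasing function $h\mapsto m^-_1(h)$. A jump of this function is thus a first-order transition.

\subsection{Main results}

We say that a layer is \emph{plus} under a measure if, almost surely, the restriction of $\gs$ to this layer has an infinite nearest neighbor cluster of pluses and no infinite cluster of minuses. A \emph{minus} layer is defined symmetrically.

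\begin{theorem}\label{main}
There exists $\gb_*\in[\gb_c(3),\gb_c(2))$ such that, for every $\gb>\gb_*$ and every $w$, one can find $n_0\ge1$ and $c>0$ with the following property. If the wall is wet at $h$, there are positive numbers $\gl_n=\gl_n(h)$, $n\ge n_0$, with $\lim_{n\to\infty} n\gl_n=0$, such that for the fields \eqref{fields}:
\begin{itemize}
\item[(i)] The layer $n$ is plus under every Gibbs state if $\gl<\gl_n$, and minus under every Gibbs state if $\gl>\gl_n$.
\item[(ii)] At $\gl=\gl_n$, the layer $n$ is plus under $\mu^+_{h,\gl_n}$ and minus under $\mu^-_{h,\gl_n}$, and
$$m^+_n(h,\gl_n)-m^-_n(h,\gl_n)\ge c .$$
\item[(iii)] If $h=\gb$, the sequence $(\gl_n)_{n\ge n_0}$ is strictly decreasing.
\end{itemize}
When $\gb$ is sufficiently large, one can take $n_0=1$.
\end{theorem}

Since the $\gl_n$ are positive and tend to zero, they take infinitely many values, each of which is a point of phase coexistence. Our second result concerns the wetting transition itself.

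\begin{theorem}\label{wetting}
Let $\gb>\gb_*$ and $w\equiv0$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] The wall is wet at $h_w$. Then there is a sequence $h_k<h_w$ converging to $h_w$ such that $h\mapsto m_1^-(h)$ is discontinuous at every $h_k$. For each $k$, some layer is minus under $\mu^-_{h_k}$ and plus under $\mu^-_h$ for all $h>h_k$.
\item[(b)] The wall is not wet at $h_w$. Then $h_w<\gb$, the function $h\mapsto m_1^-(h)$ is discontinuous at $h_w$, and for some $n\ge n_0$ the first-order line of Theorem \ref{main} satisfies
$$0<\gl_n(h)\le h-h_w\qquad\text{for all }h\in(h_w,\gb].$$
\end{itemize}
\end{theorem}

\begin{rem}
Alternative (a) is the Ising counterpart of the SOS picture of \cite{L1,L2}. Alternative (b) is first-order wetting with its prewetting line. We do not determine which one occurs. For the model \eqref{weight} the expected answer is (a) \cite{ADM1}, while (b) is expected when the couplings in the first layer are enhanced \cite{NF}.
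\end{rem}

\begin{rem}
The inequality $\gb_*<\gb_c(2)$ shows that the high layers of a film undergo first-order transitions at some temperatures at which an isolated layer has no phase transition.
\end{rem}

\subsection{Possible extensions of the result}

We do not reach the roughening point. The assumption $\gb>\gb_*$ enters only through Proposition \ref{film}, a finite-size estimate which involves neither a bulk field nor the wetting threshold, and which we expect to hold in the whole rigid phase. Our method does not give the rate of decay of $\gl_n$, which should be exponential when $w\equiv0$. Nor does it show that the Gibbs state is unique between two consecutive transitions.

\section{A heuristic picture of the phase diagram}

We first rewrite the law of one layer as a planar model and compare it with a symmetric one. We then explain why this comparison is enough to produce a first-order transition.

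\subsection{Rewriting the law of a layer}\label{rewrite}

Let $\bbT_N:=(\bbZ/N\bbZ)^2$. Let $\nu$ be the Ising measure on $\bbT_N\times\lint1,H\rint$ with fields $g$, the layer $H+1$ being frozen to minus. Fix a layer $n$. For $\gs\in\{-1,1\}^{\bbT_N}$, let $\Phi^\downarrow(\gs)$ and $\Phi^\uparrow(\gs)$ be the logarithms of the partition functions of the layers $\lint1,n-1\rint$ and $\lint n+1,H\rint$, with boundary condition $\gs$ on the layer $n$. Under $\nu$, the law of the layer $n$ is proportional to
\begin{equation}\label{marginal}
\exp\Big(\gb\sum_{x\sim y}\gs_x\gs_y+g_n\sum_x\gs_x+\Phi^\downarrow(\gs)+\Phi^\uparrow(\gs)\Big).
\end{equation}

The \emph{symmetric film} $\nu_K$ is the zero field Ising measure on $\bbT_N\times\lint-K,K\rint$, with the layer $-K-1$ frozen to plus and the layer $K+1$ frozen to minus. Let $\Psi_K(\gs)$ be the logarithm of the partition function of $K$ layers at zero field, placed between $\gs$ and a frozen plus layer. Under $\nu_K$, the law of the central layer is proportional to
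\begin{equation}\label{central}
\exp\Big(\gb\sum_{x\sim y}\gs_x\gs_y+\Psi_K(\gs)+\Psi_K(-\gs)\Big).
\end{equation}
We write $+$ and $-$ for the two constant configurations of a layer.

\begin{lemma}\label{compare}
Assume that $K+2\le n\le H-K-1$ and that $g_z=0$ for $|z-n|\le K$. Then the density of \eqref{marginal} with respect to \eqref{central}, both being normalized, is at most $e^{D}$, where
\begin{equation}\label{defD}
D:=2\big[\Psi_K(+)-\Psi_K(-)\big]-\big[\Phi^\downarrow(+)-\Phi^\downarrow(-)\big]-\big[\Phi^\uparrow(-)-\Phi^\uparrow(+)\big].
\end{equation}
\end{lemma}

\begin{proof}
Up to an additive constant which does not depend on $\gs$,
$$\Psi_K(\gs)-\Phi^\downarrow(\gs)=\log\nu\big[\text{the layer $n-K-1$ equals $+$}\ \big|\ \text{the layer $n$ equals }\gs\big].$$
By the FKG inequality this is an increasing function of $\gs$. Its oscillation is thus the difference between its values at $+$ and at $-$, namely
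$$[\Psi_K(+)-\Psi_K(-)]-[\Phi^\downarrow(+)-\Phi^\downarrow(-)].$$
Similarly, up to a constant, $\Psi_K(-\gs)-\Phi^\uparrow(\gs)$ is the logarithm of the conditional probability that the layer $n+K+1$ equals $-$. It is decreasing, with oscillation $[\Psi_K(+)-\Psi_K(-)]-[\Phi^\uparrow(-)-\Phi^\uparrow(+)]$. Hence the logarithm of the density has oscillation at most $D$. Since the density has mean one, it is at most $e^D$.
\end{proof}

\subsection{Identifying the layering mechanism}

Each bracket in \eqref{defD} is the cost of inserting one interface. For large $K$ the first one is close to $\tau N^2$, where $\tau$ is the surface tension, and the third one is at least about as large. The second one is the difference between the wall free energies of the two phases. It is close to $\tau N^2$ when the wall is wet or almost wet and $\gl n$ is small: this is Antonov's rule. In that case the three terms cancel and $D\le\delta N^2$, with $\delta$ arbitrarily small.

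\medskip

The central layer of the symmetric film is more ordered than the planar Ising model, whatever the value of $K$. For $\gb>\gb_*$ it is therefore very unlikely that a large block of this layer fails to choose a sign. A density bound $e^{\delta N^2}$ says nothing about a single block, but it does control the event that \emph{all} blocks fail, and chessboard estimates only require a bound on that event. The layer $n$ is thus always clearly plus or clearly minus, and it can only pass from one state to the other by a jump. We never need to know where the jump takes place.

\subsection{Organization of the paper}

Section \ref{prelim} gathers the consequences of monotonicity that we need, together with the Peierls and chessboard estimates. In Section \ref{secfilm} we study the symmetric film, and in Section \ref{secorder} we transfer the resulting bound to the half-space. Theorems \ref{main} and \ref{wetting} are proved in Sections \ref{secmain} and \ref{secwet}. The planar estimate which defines $\gb_*$ is proved in Appendix \ref{app}.

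\section{Preliminaries}\label{prelim}

\subsection{Order and positive correlation}

We write $\ldom$ for stochastic domination. The following consequences of the FKG inequality are standard \cite[Chapters 3 and 6]{FV}. Every Gibbs state $\mu$ satisfies $\mu^-_g\ldom\mu\ldom\mu^+_g$. The two extremal states are tail trivial and increasing in $g$. The state $\mu^-_g$ is continuous along increasing sequences of fields, and $\mu^+_g$ along decreasing ones.

\medskip

Let $\mu\ldom\mu'$ be two Gibbs states for the same fields. The DLR equation at $x$ and a monotone coupling show that $\mu'(\gs_x)-\mu(\gs_x)\ge c\,(\mu'(\gs_y)-\mu(\gs_y))$ for every $y\sim x$, with $c>0$. Hence
\begin{equation}\label{onesite}
\mu\ldom\mu'\ \text{ and }\ \mu(\gs_x)=\mu'(\gs_x)\text{ for some }x\quad\Longrightarrow\quad\mu=\mu'.
\end{equation}
We also use two facts about the model on $\bbZ^3$.

\begin{theorema}\label{bulk}
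With a constant non-zero field, the Gibbs state on $\bbZ^3$ is unique \cite[Chapter 3]{FV}. At zero field and for $\gb>\gb_c(3)$, every translation invariant Gibbs state is a convex combination of $\mu^+$ and $\mu^-$ \cite{Bo}.
\end{theorema}

The next lemma says that two states which agree far from the wall almost agree at the wall. It is a variant of the convexity argument of \cite{LML}.

\begin{lemma}\label{paste}
Assume that $\liminf_{z\to\infty}\big(m^+_z(g)-m^-_z(g)\big)=0$. For $s>0$, let $g^s$ be obtained from $g$ by subtracting $s$ from $g_1$. Then $m^-_1(g)\ge m_1^+(g^s)$.
\end{lemma}

\begin{proof}
Let $V=\lint1,M\rint^2\times\lint1,z-1\rint$. For a boundary condition $\eta$, let $p(\eta,g)$ be the logarithm of the partition function in $V$, and let $Y(\eta,g)$ be the expected sum of the spins in the first layer of $V$. Couple $\eta\sim\mu^-_g$ and $\eta'\sim\mu^+_g$ so that $\eta\le\eta'$. Let $X$ be the number of sites of the outer boundary of $V$ at which they differ. The mean of $X$ is at most $M^2(m_z^+(g)-m_z^-(g))/2+4Mz$. Since $p$ is convex in $g_1$,
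$$sY(\eta,g)\ge p(\eta,g)-p(\eta,g^s)\ge p(\eta',g)-p(\eta',g^s)-4\gb X\ge sY(\eta',g^s)-4\gb X .$$
The mean of $Y(\eta,g)$ is $M^2m_1^-(g)$. That of $Y(\eta',g^s)$ is at least $M^2m_1^+(g^s)$, because $\mu^+_{g^s}\ldom\mu^+_g$. Letting $M\to\infty$ we obtain
$$m_1^-(g)\ge m_1^+(g^s)-\frac{2\gb}{s}\big(m_z^+(g)-m_z^-(g)\big),$$
and we conclude by sending $z$ to infinity along a suitable sequence.
\end{proof}

\begin{corollary}\label{shift}
Let $\gl>0$.
\begin{itemize}
\item[(i)] If $0\le\gl'<\gl$, then $\mu^+_{h,\gl}\ldom\mu^-_{h,\gl'}$.
\item[(ii)] For every $n\ge1$, the law of the layer $n+1$ under $\mu^+_{\gb,\gl}$ is dominated by the law of the layer $n$ under $\mu^-_{\gb,\gl}$.
\end{itemize}
\end{corollary}

\begin{proof}
In this proof we allow any real boundary field. Seen from the layer $z$, the states $\mu^\pm_{h,\gl}$ have limit points as $z\to\infty$ which are Gibbs states on $\bbZ^3$ with field $-\gl$. By Theorem \ref{bulk}, the assumption of Lemma \ref{paste} holds for every $h$. Together with \eqref{onesite}, the lemma shows that $\mu^+_{h,\gl}=\mu^-_{h,\gl}$ at every continuity point of the monotone function $h\mapsto m_1^+(h,\gl)$. These points are dense, and thus
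\begin{equation}\label{hh}
\mu^+_{h,\gl}\ldom\mu^-_{h',\gl}\qquad\text{whenever }h<h'.
\end{equation}
For $h'=h+\gl-\gl'$, the fields associated with $(h',\gl)$ are at most those associated with $(h,\gl')$. This gives (i).

For (ii), \eqref{hh} shows that $\mu^+_{\gb,\gl}$ is dominated by the minimal state of the system whose first layer is frozen to plus. Shifted down by one unit, this system has fields $\gb\ind_{\{z=1\}}+w_{z+1}-\gl$. Since $w$ is non-increasing, these are at most the fields associated with $(\gb,\gl)$.
\end{proof}

\subsection{Wall free energy and surface tension}

Following \cite{FP1,FP2}, we set
\begin{equation}\label{defDelta}
\Delta(h):=\int_0^h\big(m^+_1(t)-m^-_1(t)\big)\,\dd t\qquad\text{and}\qquad\tau:=\Delta(\gb).
\end{equation}
The number $\tau$ is the surface tension of a horizontal interface, but we only use \eqref{defDelta}. The function $\Delta$ is continuous and non-decreasing. By Theorem \ref{FP} it equals $\tau$ on $[h_w,\gb]$, which is Antonov's rule.

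\begin{lemma}\label{antonov}
For the fields $g_z=h\ind_{\{z=1\}}$ and $n\ge2$, the limit
$$\Delta_n(h):=\lim_{N\to\infty}N^{-2}\big[\Phi^\downarrow(+)-\Phi^\downarrow(-)\big]$$
exists, and it decreases to $\Delta(h)$ as $n\to\infty$. In particular $N^{-2}[\Psi_K(+)-\Psi_K(-)]$ converges to $\tau_K:=\Delta_{K+1}(\gb)$, and $\tau_K\downarrow\tau$.
\end{lemma}

\begin{proof}
The limit is the difference between the pressures of the slab $\bbZ^2\times\lint1,n-1\rint$ with a plus ceiling and with a minus ceiling. It vanishes at $h=0$ by spin flip symmetry. These pressures do not depend on the lateral boundary condition. Hence $\Delta_n(h)$ is the integral over $[0,h]$ of the difference between the first layer magnetizations of two states: the maximal state with plus ceiling and the minimal state with minus ceiling. As $n\to\infty$, the former decreases to $\mu^+_t$ and the latter increases to $\mu^-_t$.
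\end{proof}

\subsection{Circuits and Peierls argument}

Let $R$ be a positive multiple of $6$, and identify a layer with $\bbZ^2$. A \emph{circuit of} $y\in\bbZ^2$ is a simple closed nearest neighbor path which surrounds $Ry$ and lies in the annulus
$$\{x\ :\ 2R/3\le|x-Ry|_\infty\le5R/6\}.$$
If $y\sim y'$, every circuit of $y$ shares a site with every circuit of $y'$, since their interiors overlap and neither is contained in the other.

We say that $y$ is \emph{good} if it has a circuit on which $\gs$ is constant, and \emph{bad} otherwise. We let $G^+$ be the increasing local event that $0$ has a circuit of pluses. A layer is \emph{ordered} under $\mu$ if, for every finite set $S$ contained in one of the four cosets of $2\bbZ^2$,
\begin{equation}\label{ordered}
\mu[\text{every }y\in S\text{ is bad}]\le\zeta^{|S|}.
\end{equation}
Here $\zeta$ is the absolute constant given by the next lemma. Note that \eqref{ordered} is preserved under weak limits.

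\begin{lemma}\label{peierls}
There exists $\zeta>0$ such that the following holds. If a layer is ordered under a tail trivial measure $\mu$, then either it is plus and $\mu(G^+)\ge9/10$, or it is minus and $\mu(G^+)\le1/10$. In the first case, the probability that a given site of the layer lies in a minus cluster of diameter at least $k$ is at most $Ce^{-ck}$, where $C$ and $c>0$ depend only on $R$.
\end{lemma}

\begin{proof}
Any finite set $S\subset\bbZ^2$ is entirely bad with probability at most $\zeta^{|S|/4}$. For small $\zeta$, the usual count of $*$-connected circuits gives the following. Almost surely the good sites have a unique infinite component $\mathcal C$. The origin belongs to $\mathcal C$ with probability at least $9/10$. The diameters of the $*$-connected components of $\bbZ^2\setminus\mathcal C$ have exponential tails.

Since circuits of neighbors meet, all the monochromatic circuits of the sites of $\mathcal C$ have the same sign $\varsigma$, and their union is an infinite connected set. Consider a path of spins $-\varsigma$ with diameter larger than $2R$. It cannot come within distance $R/2$ of $Ry$ for $y\in\mathcal C$, as it would have to cross a circuit of sign $\varsigma$. The sites $y$ which it does approach therefore form a $*$-connected subset of $\bbZ^2\setminus\mathcal C$. This gives the exponential bound, and shows that all clusters of sign $-\varsigma$ are finite.

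The sign $\varsigma$ is thus tail measurable, hence deterministic. Finally, when $0\in\mathcal C$, the event $G^+$ occurs if and only if $\varsigma=+$.
\end{proof}

\subsection{Chessboard estimates}

The measure $\nu$ of Section \ref{rewrite} is reflection positive with respect to vertical coordinate planes of sites, for every choice of $g$. We use the following consequence.

\begin{theorema}[From \cite{FILS}, see also {\cite[Chapter 10]{FV}}]\label{chess}
Assume that $2\ell$ divides $N$. Tile $\bbT_N$ by $(N/\ell)^2$ closed squares of side $\ell$ whose corners are sites. For an event $A$ determined by the spins above one square, let $\hat A$ be the intersection of its $(N/\ell)^2$ images under successive reflections in the sides of the squares. If $A_1,\dots,A_k$ are events attached to distinct squares, then
$$\nu(A_1\cap\dots\cap A_k)\le\prod_{i=1}^k\nu(\hat A_i)^{(\ell/N)^2}.$$
\end{theorema}

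\section{Order in the symmetric film}\label{secfilm}

We use the random-cluster representation with $q=2$, for which we refer to \cite{Gr}. An edge with coupling $J$ has parameter $1-e^{-2J}$, and the spins are constant on open clusters. Set $B:=\lint-5R/6,5R/6\rint^2$ and $\rho:=(1+e^{12\gb})^{-1}$. When $y$ ranges over a coset of $2\bbZ^2$, the squares $Ry+B$ are disjoint.

\begin{lemma}\label{planar}
There exists $\gb_*<\gb_c(2)$ such that, for $\gb>\gb_*$, one can find $\gep_R=\gep_R(\gb)$ tending to $0$ as $R\to\infty$ with the following property. Let $S$ be a finite subset of a coset of $2\bbZ^2$. Consider a random finite graph with non-negative couplings. Assume that it contains the squares $Ry+B$, $y\in S$, of one layer, and a random set $\Sigma$ of sites lying directly above them. Assume that all nearest neighbor edges between these sites have coupling at least $\gb$, and that $\Sigma$ dominates Bernoulli site percolation with density $\rho$.

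Sample the random-cluster measure of this graph. Call $y$ \emph{linked} if it has a circuit whose sites are all connected by open edges lying in $Ry+B$ or directly above it. Then, averaging also over the graph,
$$\mathbb P[\text{no }y\in S\text{ is linked}]\le\gep_R^{|S|}.$$
Moreover $\gep_6(\gb)\to0$ as $\gb\to\infty$.
\end{lemma}

The proof is given in Appendix \ref{app}. The set $\Sigma$ is only needed to go beyond $\gb_c(2)$. From now on $\gb>\gb_*$, and $R$ is fixed so that
\begin{equation}\label{choiceR}
\gep_R\le\zeta/2 .
\end{equation}
We take $R=6$ when $\gb$ is large enough for this choice to be allowed.

\begin{proposition}\label{film}
\begin{itemize}
\item[(i)] For every $K\ge1$ and every multiple $N$ of $4R$, the $\nu_K$-probability that all the $(N/2R)^2$ sites $y$ of a given coset are bad in the central layer is at most $\gep_R^{(N/2R)^2}$.
\item[(ii)] For every $h\ge0$, every layer is plus under $\mu^+_h$, and $\mu^+_h(G^+)\ge9/10$. Every layer is minus under the bulk phase $\mu^-$, and $\mu^-(G^+)\le1/10$.
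\end{itemize}
\end{proposition}

\begin{proof}
(i) We fold the film as in \cite{vB}. Let $\bar x$ be the mirror image of $x$ in the central layer, and set
$$\Sigma:=\{x\ :\ 1\le x_3\le K,\ \gs_x=\gs_{\bar x}\}.$$
Condition on $\Sigma$ and on the pairs $(\gs_x,\gs_{\bar x})$ for $x\notin\Sigma$, $x_3\ge1$. The remaining variables are the spins of the central layer and those of $\Sigma$. Group each edge $xy$ above the central layer with its mirror image. The sum $\gs_x\gs_y+\gs_{\bar x}\gs_{\bar y}$ equals $2\gs_x\gs_y$ if both ends carry remaining variables. It equals $0$ if exactly one end does, and is constant otherwise. This also applies to the edges which touch the frozen layers, since these layers have opposite signs.

The conditional law is therefore a ferromagnetic Ising model with no field on the union of $\Sigma$ and the central layer, with couplings $\gb$ or $2\gb$. Given all other spins, each value of $\gs_x$ has probability at least $\rho$. Hence the trace of $\Sigma$ on the layer $1$ dominates Bernoulli percolation with density $\rho$. A linked site is good, so Lemma \ref{planar} gives the bound.

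(ii) Apply Lemma \ref{planar} to the random-cluster representation of $\mu^+_h$ in a finite volume. The boundary field and the plus boundary condition are represented by a ghost vertex, and $\Sigma$ is the whole layer above the one under consideration. The bound passes to infinite volume. As in Lemma \ref{peierls}, the linked sites have an infinite component, which contains $0$ with probability at least $9/10$ and whose complement has finite $*$-connected components. Its circuits belong to one infinite open cluster, whose spin is plus. This proves the claim for $\mu^+_h$. The same argument applies to $\mu^+$, and thus to $\mu^-$ by symmetry.
\end{proof}

By (ii) we have $\mu^+\ne\mu^-$ for all $\gb>\gb_*$. Hence $\gb_*\ge\gb_c(3)$, and Theorems \ref{FP} and \ref{bulk} apply.

\section{Order in the layers of the half-space}\label{secorder}

\subsection{The high layers}

The following result is the main step of the proof.

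\begin{proposition}\label{key}
There exist $h_0\in(0,h_w)$, $\gep_0>0$ and $n_1\ge1$ such that the layer $n$ is ordered under $\mu^-_{h,\gl}$ whenever
$$n\ge n_1,\qquad h\in[h_0,\gb],\qquad \gl\in[0,\gep_0/n].$$
\end{proposition}

\begin{proof}
Choose $\delta>0$ such that $e^{4R^2\delta}\le2$. Using Lemma \ref{antonov} and the continuity of $\Delta$, fix $K$ and $h_0\in(0,h_w)$ such that
$$\tau_K\le\tau+\delta/8\qquad\text{and}\qquad\Delta(h_0)\ge\tau-\delta/8 .$$
Set $\gep_0:=\delta/32$. We first allow $\gl\in[0,2\gep_0/n]$, and consider the measure $\nu$ with fields \eqref{fields} and $H\ge n+K+1$. Let $\gamma:=\sum_{|z-n|\le K}|g_z|$. For $n\ge K+2$ we have $\gamma\le(2K+1)(w_{n-K}+\gl)$. We can thus choose $n_1\ge K+2$, independently of $h$ and $\gl$, so that for $n\ge n_1$
\begin{equation}\label{tails}
2\gamma+2\sum_{z>n}w_z\le\delta/4 .
\end{equation}

Let $g'$ be obtained from $g$ by setting to zero the fields of the layers $\lint n-K,n+K\rint$. This changes the probability of any event by a factor at most $e^{2\gamma N^2}$. We now estimate the brackets in \eqref{defD} for the fields $g'$.

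By FKG, the derivative of $\Phi^\downarrow(+)-\Phi^\downarrow(-)$ with respect to the field of one layer lies in $[0,2N^2]$. Since $g'_z\ge h\ind_{\{z=1\}}-\gl$ for $z<n$, Lemma \ref{antonov} gives
$$\Phi^\downarrow(+)-\Phi^\downarrow(-)\ge N^2\big(\Delta(h)-2\gl n+o(1)\big)\ge N^2\big(\tau-\delta/4+o(1)\big)$$
as $N\to\infty$. At zero field, $\Phi^\uparrow(-)-\Phi^\uparrow(+)$ equals $\Psi_{H-n}(+)-\Psi_{H-n}(-)$ by symmetry. Its derivative with respect to the field of one layer lies in $[-2N^2,0]$. Since $g'_z\le w_z$ for $z>n$,
$$\Phi^\uparrow(-)-\Phi^\uparrow(+)\ge N^2\Big(\tau-2\sum_{z>n}w_z+o(1)\Big).$$
Finally $\Psi_K(+)-\Psi_K(-)\le N^2(\tau+\delta/8+o(1))$. Together with \eqref{tails}, these three bounds yield $D+2\gamma N^2\le\delta N^2$ for $N$ large. By Lemma \ref{compare}, the law of the layer $n$ under $\nu$ has a density at most $e^{\delta N^2}$ with respect to that of the central layer under $\nu_K$.

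Let $N$ be a multiple of $4R$, and fix a coset. The squares $Ry+\lint-R,R\rint^2$, for $y$ in this coset, tile $\bbT_N$. The event that $y$ is bad is invariant under the symmetries of its square. Theorem \ref{chess} with $\ell=2R$, Proposition \ref{film}(i) and \eqref{choiceR} give, for every subset $S$ of the coset,
\begin{equation}\label{torusbound}
\nu[\text{every }y\in S\text{ is bad}]\le\Big(e^{\delta N^2}\gep_R^{(N/2R)^2}\Big)^{|S|(2R/N)^2}=\big(e^{4R^2\delta}\gep_R\big)^{|S|}\le\zeta^{|S|}.
\end{equation}

It remains to pass to infinite volume. For fixed $H$, the pressure of the slab $\bbZ^2\times\lint1,H\rint$ with minus ceiling is convex in $\gl$. It is differentiable outside a countable set, and at such values the slab has a unique Gibbs state \cite{LML}. This state is then the limit of $\nu$ as $N\to\infty$, and satisfies \eqref{torusbound}. Approaching a given $\gl\in[0,\gep_0/n]$ from above along such values, we obtain \eqref{ordered} for the minimal state of the slab. As $H\to\infty$ this state increases to $\mu^-_{h,\gl}$, and the result follows.
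\end{proof}

\subsection{All the layers at low temperature}

The next statement is only used for the last assertion of Theorem \ref{main}.

\begin{proposition}\label{lowT}
If $\gb$ is sufficiently large, every layer is ordered under $\mu^-_{h,\gl}$, for all $h$ and $\gl$.
\end{proposition}

\begin{proof}
Let $\Phi(\gs):=g_n\sum_x\gs_x+\Phi^\downarrow(\gs)+\Phi^\uparrow(\gs)$. This function is translation invariant. It is supermodular, because the FKG lattice condition is inherited by marginals.

Fix one of the $14$ non-constant patterns on a unit square, and let $j$ be its number of pluses. Successive reflections turn it into a $2$-periodic configuration $\gs$ of the layer. Each site carries a plus in exactly $j$ of the four translates of $\gs$ by vectors of $\{0,1\}^2$. Repeatedly replacing two of these translates by their maximum and minimum, we obtain
$$4\Phi(\gs)\le j\Phi(+)+(4-j)\Phi(-)\le4\max(\Phi(+),\Phi(-)).$$
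Moreover $\gs$ has at least $N^2$ edges with opposite spins. By \eqref{marginal}, its probability is at most $e^{-2\gb N^2}$.

With $R=6$, the square of a bad site contains $144$ unit squares, and one of them carries a non-constant pattern. Theorem \ref{chess} with $\ell=1$ and a union bound show that all the sites of a subset $S$ of a coset are bad with probability at most $(144\cdot14\,e^{-2\gb})^{|S|}$. For large $\gb$ this gives \eqref{torusbound}, and we pass to the limit as before.
\end{proof}

\section{The layering transitions in the bulk field}\label{secmain}

\subsection{A bound on the thickness of the film}

To use Proposition \ref{key}, we must check that the layer $n$ becomes minus before $\gl$ leaves the interval $[0,\gep_0/n]$.

\begin{lemma}\label{thick}
For every $\gep\in(0,\gep_0]$ and all sufficiently large $n$, the layer $n$ is minus under $\mu^-_{\gb,\gep/n}$.
\end{lemma}

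\begin{proof}
Set $u^0_z:=-\gb\ind_{\{z=1\}}$, $u^1_z:=\gb\ind_{\{z=1\}}+w_z$ and $u^t:=(1-t)u^0+tu^1$. Let $Z(t,\gl)$ and $\langle\cdot\rangle_{t,\gl}$ be the partition function and the expectation in $\lint1,M\rint^3$, with fields $u^t-\gl$ and minus boundary condition. We compute
$$\log\frac{Z(1,0)Z(0,\gl)}{Z(0,0)Z(1,\gl)}$$
by differentiating either in $\gl$ or in $t$. This gives
$$\int_0^\gl\sum_x\big(\langle\gs_x\rangle_{1,s}-\langle\gs_x\rangle_{0,s}\big)\dd s=\int_0^1\sum_x(u^1_{x_3}-u^0_{x_3})\big(\langle\gs_x\rangle_{t,0}-\langle\gs_x\rangle_{t,\gl}\big)\dd t .$$
The terms on the left are non-negative, and we keep only those with $x_3\le n$. Dividing by $M^2$ and letting $M\to\infty$, we obtain
\begin{equation}\label{maxwell}
\int_0^\gl\sum_{z\le n}\big(m^-_z(u^1-s)-m_z^-(u^0-s)\big)\dd s\le\kappa(\gl),
\end{equation}
where
$$\kappa(\gl):=\int_0^1\sum_{z\ge1}(u^1_z-u^0_z)\big(m^-_z(u^t)-m_z^-(u^t-\gl)\big)\dd t .$$
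The minimal state is continuous along increasing fields and $u^1-u^0$ is summable. Hence $\kappa(\gl)\to0$ as $\gl\downarrow0$.

The field $u^0$ represents a frozen minus layer, so that $m^-_z(u^0-s)\le-m^*$. By Corollary \ref{shift}(ii) and monotonicity, $m_z^-(u^1-s)\ge m_n^-(\gb,\gl)$ for $z\le n$ and $s\le\gl$. With $\gl=\gep/n$, \eqref{maxwell} thus yields
$$m^-_n(\gb,\gep/n)\le-m^*+\kappa(\gep/n)/\gep=-m^*+o(1).$$

Shift the measure $\mu^-_{\gb,\gep/n}$ down by $n$. Any limit point as $n\to\infty$ is a Gibbs state on $\bbZ^3$ at zero field. It dominates $\mu^-$ and has magnetization at most $-m^*$ in the layer $0$, so it coincides with $\mu^-$ on this layer. By Proposition \ref{film}(ii), the probability of $G^+$ in the layer $n$ is therefore smaller than $9/10$ for large $n$. The layer is ordered by Proposition \ref{key}, and Lemma \ref{peierls} shows that it is minus.
\end{proof}

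\subsection{Proof of Theorem \ref{main}}

Let $n_0\ge n_1$ be such that the conclusion of Lemma \ref{thick} holds with $\gep=\gep_0$ for all $n\ge n_0$. Let the wall be wet at $h$, so that $h\ge h_w$. Fix $n\ge n_0$, and let $\pi(\gl)$ be the probability of $G^+$ in the layer $n$ under $\mu^-_{h,\gl}$. The function $\pi$ is non-increasing and right-continuous. By Proposition \ref{key} and Lemma \ref{peierls}, on $[0,\gep_0/n]$ it takes no value in $(1/10,9/10)$, and its value tells whether the layer is plus or minus.

Since $w\ge0$ and the wall is wet, we have $\mu^+_h=\mu^-_h\ldom\mu^-_{h,0}$. Hence $\pi(0)\ge9/10$ by Proposition \ref{film}(ii). Since $h\le\gb$, Lemma \ref{thick} gives $\pi(\gep_0/n)\le1/10$. Set
$$\gl_n:=\inf\{\gl\ge0\ :\ \pi(\gl)\le1/10\}.$$
By right-continuity, $\gl_n>0$ and $\pi(\gl_n)\le1/10$. The layer $n$ is thus plus under $\mu^-_{h,\gl}$ for $\gl<\gl_n$, and minus under $\mu^-_{h,\gl_n}$. Applying Lemma \ref{thick} with an arbitrary $\gep$ shows that $n\gl_n\to0$.

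\medskip

For $\gl<\gl_n$, every Gibbs state dominates $\mu^-_{h,\gl}$. For $\gl>\gl_n$, every Gibbs state is dominated by $\mu^-_{h,\gl_n}$, by Corollary \ref{shift}(i). This proves (i).

\medskip

Corollary \ref{shift}(i) and the continuity of the maximal state along decreasing fields give
$$\mu^+_{h,\gl_n}=\lim_{\gl\uparrow\gl_n}\mu^-_{h,\gl}.$$
Under this tail trivial measure, the layer $n$ is therefore ordered and $G^+$ has probability at least $9/10$. Hence the layer is plus. In a monotone coupling of $\mu^-_{h,\gl_n}$ and $\mu^+_{h,\gl_n}$, the two configurations differ in the square $\lint-R,R\rint^2$ of the layer $n$ with probability at least $8/10$. A union bound gives
$$\tfrac12(2R+1)^2\big(m_n^+(h,\gl_n)-m^-_n(h,\gl_n)\big)\ge8/10,$$
which completes the proof of (ii).

\medskip

Let $h=\gb$. The layer $n$ is minus under $\mu^-_{\gb,\gl_n}$. By Corollary \ref{shift}(ii), the layer $n+1$ is minus under $\mu^+_{\gb,\gl_n}$. In view of (i) and (ii) for the layer $n+1$, this forces $\gl_{n+1}<\gl_n$, which is (iii).

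\medskip

Finally, when $\gb$ is large, Proposition \ref{lowT} shows that for every $n\ge1$ the function $\pi$ avoids $(1/10,9/10)$ on the whole half-line. Since $\pi(\gl)\to0$ as $\gl\to\infty$, the argument above applies with $n_0=1$. \qed

\section{The wetting transition}\label{secwet}

In this section $w\equiv0$. By Proposition \ref{key} with $\gl=0$, every layer $n\ge n_1$ is either plus or minus under $\mu^-_h$, for all $h\in[h_0,\gb]$.

\subsection{Minus layers above a wall which is not wet}

\begin{lemma}\label{dry}
If $h\in[h_0,\gb]$ and the wall is not wet at $h$, then infinitely many layers are minus under $\mu^-_h$.
\end{lemma}

\begin{proof}
Assume that all layers of large index are plus. Average the first $k$ downward shifts of $\mu^-_h$. Any limit point as $k\to\infty$ is a translation invariant Gibbs state on $\bbZ^3$ at zero field, hence a convex combination of $\mu^+$ and $\mu^-$ by Theorem \ref{bulk}. The exponential bound of Lemma \ref{peierls} is uniform over the plus layers, so under this limit point no layer contains an infinite minus cluster. By Proposition \ref{film}(ii), the limit point is $\mu^+$. In particular
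$$\limsup_{z\to\infty}m_z^-(h)\ge m^*.$$

On the other hand $\limsup_{z\to\infty}m_z^+(h)\le m^*$, because the limit points of the shifts of $\mu^+_h$ are dominated by $\mu^+$. Lemma \ref{paste} thus applies, and gives $m_1^-(h)\ge m_1^+(h-s)$ for all $s>0$. By the GHS inequality, $m_1^+$ is concave on $[0,\infty)$, hence continuous at $h>0$. Therefore $m_1^-(h)=m_1^+(h)$. By \eqref{onesite} the wall is wet at $h$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{wetting}}

Assume first that the wall is wet at $h_w$. By Proposition \ref{film}(ii), every layer is plus under $\mu^-_{h_w}$. Fix $h'\in[h_0,h_w)$. By Theorem \ref{FP} and Lemma \ref{dry}, some layer $n\ge n_1$ is minus under $\mu^-_{h'}$.

For this layer, the function $h\mapsto\mu^-_h(G^+)$ is non-decreasing and left-continuous, and it takes no value in $(1/10,9/10)$ on $[h_0,\gb]$. Let $\hat h$ be the supremum of the values of $h$ at which it is at most $1/10$. By left-continuity the layer is minus under $\mu^-_{\hat h}$, so that $h'\le\hat h<h_w$. It is plus under $\mu^-_h$ for all $h>\hat h$.

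The measures $\mu^-_{\hat h}$ and $\lim_{h\downarrow\hat h}\mu^-_h$ are thus two distinct Gibbs states for the same fields, and the second dominates the first. By \eqref{onesite}, $m_1^-$ is discontinuous at $\hat h$. Since $h'$ can be taken arbitrarily close to $h_w$, this proves (a).

\medskip

Assume now that the wall is not wet at $h_w$. Then $h_w<\gb$ by Theorem \ref{FP}. Using the right-continuity of $m_1^+$ and \eqref{onesite}, we have
$$\lim_{h\downarrow h_w}m^-_1(h)=\lim_{h\downarrow h_w}m^+_1(h)=m_1^+(h_w)>m_1^-(h_w).$$
By Lemma \ref{dry}, some layer $n\ge n_0$ is minus under $\mu^-_{h_w}$. Let $h\in(h_w,\gb]$ and $\gl=h-h_w$. The fields associated with $(h,\gl)$ are at most those associated with $(h_w,0)$, so the layer $n$ is minus under $\mu^-_{h,\gl}$. Theorem \ref{main} then gives $0<\gl_n(h)\le h-h_w$, which proves (b). \qed

\appendix

\section{The planar estimate}\label{app}

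We prove Lemma \ref{planar}. The idea is that the sites of $\Sigma$ provide detours which strictly enhance the connectivity of the layer, in the spirit of \cite{BGK}. Set $p:=1-e^{-2\gb}$, and let $p_c$ be the critical parameter of the planar random-cluster model with $q=2$.

\subsection{Reduction to a planar model}

Since $\Sigma$ dominates Bernoulli percolation, we can construct, jointly with the graph, independent variables $\xi_x$ indexed by the sites of the squares, as follows. With probability $1-\rho$ we have $\xi_x=\emptyset$. Otherwise $\xi_x$ is a uniformly chosen neighbor of $x$ in the layer, and in that case the site $x'$ directly above $x$ belongs to $\Sigma$. The random-cluster configuration is sampled afterwards, given the graph.

Call an edge $xy$ of a square \emph{doubled} if $\xi_x=y$ and $\xi_y=x$. Doubled edges share no endpoint. Each of them comes with a detour $x,x',y',y$ in the graph, and these detours are disjoint.

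Keep only the edges of the squares and of these detours, and lower their couplings to $\gb$. By the comparison inequalities for random-cluster measures \cite[Chapter 3]{Gr}, the original configuration dominates a product, over the squares, of free random-cluster measures on these smaller graphs.

Declare a doubled edge open if it is open itself or if its detour is entirely open. By the series and parallel laws, we obtain on each square the free planar random-cluster measure $\phi_\xi$ with coupling $\gb+\gb_1$ on doubled edges and $\gb$ on the others, where $\tanh\gb_1=(\tanh\gb)^3$. An open circuit of $y$ for this measure makes $y$ linked. The variables $\xi$ are independent in different squares. Hence the bound of the lemma holds with
$$\gep_R:=\bar\phi[\text{$0$ has no open circuit}],$$
where $\bar\phi$ is the average of $\phi_\xi$ over $\xi$, on the square $B$.

\subsection{Strict enhancement}

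Fix an edge $e=xy$ of $B$ and the states $\omega$ of all other edges. Changing $(\xi_x,\xi_y)$ modifies the couplings of at most three edges, between the values $\gb$ and $\gb+\gb_1$. It thus changes the joint probability of $\xi$ and $\omega$ by a factor bounded in terms of $\gb$ only. Given $\omega$, the edge $e$ is therefore doubled with probability at least $a(\gb)>0$, where $a$ can be chosen continuous in $\gb$ and independent of $R$.

Let $f_\omega(r)$ be equal to $r$ if $x$ and $y$ are connected in $\omega$, and to $r/(2-r)$ otherwise. This is the conditional probability that $e$ is open when its parameter is $r$. With $p_1:=1-e^{-2(\gb+\gb_1)}$, we get
$$\bar\phi[e\text{ is open}\mid\omega]\ge(1-a)f_\omega(p)+af_\omega(p_1)\ge f_\omega(p'),$$
for some $p'=p'(\gb)\in(p,1)$ which is continuous in $\gb$. By Holley's criterion \cite[Chapter 2]{Gr}, $\bar\phi$ dominates the free random-cluster measure on $B$ with parameter $p'$.

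At $\gb=\gb_c(2)$ we have $p'>p=p_c$. By continuity, there exists $\gb_*<\gb_c(2)$ such that $p'>p_c$ for all $\gb>\gb_*$.

For such $\gb$ the dual model is subcritical. By \cite[Theorem 1.2]{DRT}, under the wired dual measure in a box of radius $k$, the center is connected to the boundary with probability at most $e^{-ck}$. If $0$ has no open circuit, a dual open path crosses the annulus. This path passes through one of at most $CR$ dual sites in the middle of the annulus, and travels from there a distance of order $R$ inside it. Since the wired boundary condition is the most favorable one for this path, we obtain $\gep_R\le CRe^{-c'R}$ for large $R$. Finally, for $R=6$, all the edges of $B$ are open with probability tending to one as $\gb\to\infty$. \qed

\begin{thebibliography}{99}

\bibitem{ADM1} K.~S. Alexander, F. Dunlop and S. Miracle-Sol\'e, \emph{Layering in the Ising model}, J. Stat. Phys. \textbf{141} (2010), 217--241.

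\bibitem{ADM2} K.~S. Alexander, F. Dunlop and S. Miracle-Sol\'e, \emph{Layering and wetting transitions for an SOS interface}, J. Stat. Phys. \textbf{142} (2011), 524--576.

\bibitem{Ba} A.~G. Basuev, \emph{Ising model in half-space: a series of phase transitions in low magnetic fields}, Theoret. and Math. Phys. \textbf{153} (2007), 1539--1574.

\bibitem{vB} H. van Beijeren, \emph{Interface sharpness in the Ising system}, Comm. Math. Phys. \textbf{40} (1975), 1--6.

\bibitem{BGK} C.~E. Bezuidenhout, G.~R. Grimmett and H. Kesten, \emph{Strict inequality for critical values of Potts models and random-cluster processes}, Comm. Math. Phys. \textbf{158} (1993), 1--16.

\bibitem{Bo} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields \textbf{135} (2006), 153--168.

\bibitem{CM} F. Cesi and F. Martinelli, \emph{On the layering transition of an SOS surface interacting with a wall. I. Equilibrium results}, J. Stat. Phys. \textbf{82} (1996), 823--913.

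\bibitem{DM} E.~I. Dinaburg and A.~E. Mazel, \emph{Layering transition in SOS model with external magnetic field}, J. Stat. Phys. \textbf{74} (1994), 533--563.

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, \emph{Sharp phase transition for random-cluster and Potts models via decision trees}, Ann. of Math. \textbf{189} (2019), 75--99.

\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E.~H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. \textbf{62} (1978), 1--34.

\bibitem{FP1} J. Fr\"ohlich and C.-E. Pfister, \emph{Semi-infinite Ising model. I. Thermodynamic functions and phase diagram in absence of magnetic field}, Comm. Math. Phys. \textbf{109} (1987), 493--523.

\bibitem{FP2} J. Fr\"ohlich and C.-E. Pfister, \emph{Semi-infinite Ising model. II. The wetting and layering transitions}, Comm. Math. Phys. \textbf{112} (1987), 51--74.

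\bibitem{Gr} G.~R. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{HP} M. Hasenbusch and K. Pinn, \emph{Computing the roughening transition of Ising and solid-on-solid models by BCSOS model matching}, J. Phys. A \textbf{30} (1997), 63--80.

\bibitem{IV} D. Ioffe and Y. Velenik, \emph{Low-temperature interfaces: prewetting, layering, faceting and Ferrari--Spohn diffusions}, Markov Process. Related Fields \textbf{24} (2018), 487--537.

\bibitem{KS} R. Koteck\'y and S.~B. Shlosman, \emph{First-order phase transitions in large entropy lattice models}, Comm. Math. Phys. \textbf{83} (1982), 493--515.

\bibitem{L1} H. Lacoin, \emph{Wetting and layering for Solid-on-Solid I: Identification of the wetting point and critical behavior}, Comm. Math. Phys. \textbf{362} (2018), 1007--1048.

\bibitem{L2} H. Lacoin, \emph{Wetting and layering for Solid-on-Solid II: Layering transitions, Gibbs states, and regularity of the free energy}, J. \'Ec. polytech. Math. \textbf{7} (2020), 1--62.

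\bibitem{LML} J.~L. Lebowitz and A. Martin-L\"of, \emph{On the uniqueness of the equilibrium state for Ising spin systems}, Comm. Math. Phys. \textbf{25} (1972), 276--282.

\bibitem{MM} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977), 245--262.

\bibitem{NF} H. Nakanishi and M.~E. Fisher, \emph{Multicriticality of wetting, prewetting, and surface transitions}, Phys. Rev. Lett. \textbf{49} (1982), 1565--1568.

\bibitem{dOG} M.~J. de Oliveira and R.~B. Griffiths, \emph{Lattice-gas model of multiple layer adsorption}, Surface Science \textbf{71} (1978), 687--694.

\bibitem{PSW} R. Pandit, M. Schick and M. Wortis, \emph{Systematics of multilayer adsorption phenomena on attractive substrates}, Phys. Rev. B \textbf{26} (1982), 5112--5140.

\end{thebibliography}

\end{document}
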